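\documentclass[11pt]{amsart}
\usepackage{a4wide,enumerate,amsmath,amssymb}
\allowdisplaybreaks
\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\dd}{{\mathrm d}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bu}{\bar u}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp range of the central limit theorem]{The sharp range of the central limit theorem for diffusions with attractive or repulsive Riesz potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ Brownian particles in $\R^d$, $d\ge3$, whose interaction potential $|x|^{-\lambda}$, $0<\lambda<d$, is smoothed at distance $N^{-\beta}$ with arbitrary $\beta>0$. For repulsive forces, and for attractive forces with $\beta\lambda\le1$, the fluctuations around the mean-field equation are asymptotically centered Gaussian if and only if $(2\lambda-d)\min\{\beta,1/\lambda\}<1/2$. In particular, the threshold for the repulsive gas without cutoff is $\lambda=2d/3$. For attractive forces with $\beta\lambda>1$, bound pairs form and the threshold is $\lambda=2(d-2)/3$. The only case left undecided is the attractive one with $d=3$, $\lambda\ge2$, $\beta\lambda>1$. The proof combines a local law of large numbers down to the interparticle distance with an evolution equation for two-particle statistics.
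\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The empirical measure of $N$ weakly interacting diffusions typically differs from its mean-field limit by a Gaussian field of size $N^{-1/2}$. If the interaction is singular, close pairs of particles cause a second error, which may be the larger one. In this paper, we determine which of the two errors dominates for Riesz potentials.

Our starting point is the central limit theorem of Chen, Holzinger, and J\"ungel \cite{CHJ}. It covers attractive and repulsive potentials $|x|^{-\lambda}$ with $\lambda<d-2$, mollified at distance $N^{-\beta}$ with $\beta<1/(8\lambda+12)$. We allow every $\lambda<d$ and every $\beta>0$. Apart from one parameter region in dimension three, the conditions that we obtain are necessary and sufficient.

\subsection{The setting}

Let $\Phi(x)=|x|^{-\lambda}$, and let $V^\eta$ be a smoothed version of $\Phi$ at the scale $\eta=N^{-\beta}$. The particles solve
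\begin{equation}\label{1.X}
 \dd X_i=\frac1N\sum_{j=1}^NK(X_i-X_j)\dd t+\sqrt2\,\dd W_i,\qquad K=\kappa\na V^\eta,\quad i=1,\dots,N.
\end{equation}
The force is attractive for $\kappa>0$ and repulsive for $\kappa<0$. The diffusion constant has been absorbed in $\kappa$ by a change of time. The intermediate and the limiting equations are
\begin{equation}\label{1.u}
 \pa_t\bu=\Delta\bu-\diver(\bu\,K*\bu),\qquad \pa_tu=\Delta u-\kappa\diver(u\,\na\Phi*u),\qquad \bu(0)=u(0)=u_0.
\end{equation}
Following \cite{CHJ}, we center at $\bu$ and set
\[
 \mu_t=\frac1N\sum_{i=1}^N\delta_{X_i(t)},\qquad \nu_t=\mu_t-\bu(t),\qquad \mathcal F^N_t=\sqrt N\,\nu_t.
\]

Let $\mathcal E$ be the space of smooth functions all of whose derivatives are $O(\la x\ra^q)$ for a common $q$, where $\la x\ra=(1+|x|^2)^{1/2}$. For $\phi\in\mathcal E$, let $\bar T^t_\phi(s)$ be the solution to
\begin{equation}\label{1.back}
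 \pa_s\psi+\mathcal L_s\psi=0,\quad\psi(t)=\phi,\qquad \mathcal L_s\psi=\Delta\psi+b\cdot\na\psi-K*(\bu\na\psi),\quad b=K*\bu.
\end{equation}
We write $T^t_\phi(s)$ for the solution with $(\kappa\na\Phi,u)$ in place of $(K,\bu)$. Let $\mathcal F$ be the centered Gaussian process with
\begin{equation}\label{1.cov}
 \E\la\mathcal F_t,\phi\ra\la\mathcal F_{t'},\phi'\ra=\operatorname{Cov}_{u_0}\big(T^t_\phi(0),T^{t'}_{\phi'}(0)\big)+2\int_0^{t\wedge t'}\la u,\na T^t_\phi\cdot\na T^{t'}_{\phi'}\ra\dd s.
\end{equation}
We say that \emph{the central limit theorem holds} if, for all $\phi_1,\dots,\phi_n\in\mathcal E$, the process $(\la\mathcal F^N,\phi_k\ra)_{k\le n}$ converges in law in $C([0,T];\R^n)$ to $(\la\mathcal F,\phi_k\ra)_{k\le n}$.

It\^o's formula gives
\begin{gather}
 \dd\la\nu,\psi\ra=\la\nu,\pa_s\psi+\mathcal L_s\psi\ra\dd s+Q_s(\psi)\dd s+\frac{\sqrt2}N\sum_i\na\psi(X_i)\cdot\dd W_i,\label{1.ito}\\
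 Q_s(\psi)=\la\nu_s\otimes\nu_s,F^\psi\ra,\qquad F^\psi(x,y)=\tfrac12(\na\psi(x)-\na\psi(y))\cdot K(x-y).\nonumber
\end{gather}
Hence $\la\mathcal F^N_t,\phi\ra=\mathcal G_t(\phi)+\sqrt N\,\mathcal R_t(\phi)$, where
\begin{equation}\label{1.GR}
 \mathcal G_t(\phi)=\la\mathcal F^N_0,\bar T^t_\phi(0)\ra+\sqrt{\frac2N}\sum_i\int_0^t\na\bar T^t_\phi(s,X_i)\cdot\dd W_i,\quad \mathcal R_t(\phi)=\int_0^tQ_s(\bar T^t_\phi(s))\dd s.
\end{equation}
We will see that $\mathcal G$ converges to $\mathcal F$. The question is therefore how $\mathcal R$ compares with $N^{-1/2}$.

\subsection{State of the art}

Fluctuations of moderately interacting particles were first studied by Oelschl\"ager \cite{Oel}, who subtracted a deterministic correction and used the backward equation. Jourdain and M\'el\'eard \cite{JM} considered a logarithmic scaling. Attractive Riesz potentials were treated in \cite{CHJ}. For quantitative laws of large numbers in the moderate regime, see \cite{ORT,CGH}.

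For singular forces without cutoff, Wang, Zhao, and Zhu \cite{WZZ} proved a central limit theorem that includes the two-dimensional vortex model. Duerinckx and Jabin \cite{DJ} treated square-integrable forces, and Hao, Zhang, and Zhao \cite{HZZ} singular kinetic systems. The closest results are due to Delgadino, Gvalani, and Rosenzweig \cite{DGR} and to Wang and Zhao \cite{WZ}. They prove central limit theorems for the repulsive Riesz gas in the range $\lambda<d/2$, with an explicit rate in \cite{WZ}. Both works rest on a uniform bound for a partition function. This bound fails for $\lambda\ge d/2$, and it has no analogue for attractive Riesz potentials; see \cite{DGR}. We show that the central limit theorem nevertheless persists up to $\lambda=2d/3$, and not further.

Several of our tools are adapted from earlier work. The centered correlation measures of Section~\ref{sec.quad} are pathwise versions of the linear correlations in \cite{DJ}. Weighted heat-kernel norms over all scales were used for deterministic particles by Nguyen and Serfaty \cite{NS}. The partial Girsanov transform is due to Jabir, Talay, and Toma\v sevi\'c \cite{JTT}; see also \cite{Tom}. Our convexity estimate is modeled on the interaction Morawetz inequality \cite{CKSTT}.

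\subsection{Main results}

Our assumptions are as follows.
\begin{itemize}
\item[(A1)] Parameters: $d\ge3$, $0<\lambda<d$, $\kappa\in\R\setminus\{0\}$, and $\eta=N^{-\beta}$ with $\beta>0$.
\item[(A2)] Potential: $V^\eta(x)=\eta^{-\lambda}V^1(x/\eta)$, where $V^1$ is smooth, radial, and nonincreasing in $|x|$, $|\mathrm D^jV^1|\le C_j\la x\ra^{-\lambda-j}$ for all $j$, and $V^1/\Phi\to1$ at infinity.
\item[(A3)] Data: The $X_i(0)$ are i.i.d.\ with a Schwartz density $u_0$ and independent of the independent Brownian motions $W_i$. The limiting equation has a solution $u\in C([0,T];\mathcal S(\R^d))$.
\end{itemize}
The mollified potentials of \cite{CHJ} satisfy (A2). For $\lambda\le d-2$ they are radial and superharmonic, hence monotone; for larger $\lambda$ it suffices to take a radially nonincreasing mollifier. The solution in (A3) exists for short times. If $\lambda<d-1$, it exists as long as it stays bounded (Appendix~\ref{app.pde}). No smallness of $u_0$ is needed.

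\begin{theorem}[Sharp range of the central limit theorem]\label{thm.clt}
Let (A1)--(A3) hold.
\begin{enumerate}[\rm(i)]
\item Let $\kappa<0$ or $\beta\lambda\le1$. The central limit theorem holds if and only if
\[
 (2\lambda-d)\min\{\beta,1/\lambda\}<\tfrac12.
\]
\item Let $\kappa>0$ and $\beta\lambda>1$, and let $\lambda<2$ if $d=3$. The central limit theorem holds if and only if $\lambda<\frac23(d-2)$.
\end{enumerate}
\end{theorem}

For instance, for the three-dimensional Keller--Segel system ($\lambda=1$, $\kappa>0$), the central limit theorem holds if and only if $\beta\le1$. This allows cutoffs far below the interparticle distance $N^{-1/3}$.

The second theorem describes the competing error. We distinguish three regimes:
\[
 \text{I: }\beta\lambda<1;\qquad \text{II: }\beta\lambda=1,\text{ or }\beta\lambda>1\text{ and }\kappa<0;\qquad \text{III: }\beta\lambda>1\text{ and }\kappa>0.
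\]
We set
\begin{equation}\label{1.par}
 a=\max\{\eta,N^{-1/\lambda}\},\qquad \theta=N^{-1}a^{d-2\lambda},\qquad \omega=\begin{cases}TNa^{d-2}&\text{in regime III},\\0&\text{otherwise}.\end{cases}
\end{equation}
At distance $N^{-1/\lambda}$, the pair energy $\Phi/N$ is of the order of the temperature. The number $\omega$ is the order of the fraction of particles that get caught in bound pairs. Let $\phi_*(x)=|x|^2/2$.

\begin{theorem}[Size of the non-Gaussian error]\label{thm.err}
Let (A1)--(A3) hold, let $\lambda<d-2$ in regime III, and let $\phi\in\mathcal E$.
\begin{enumerate}[\rm(i)]
\item There is $c>0$ such that, for every $\eps>0$,
\[
 \E\sup_{t\le T}|\mathcal R_t(\phi)|\le C_\eps\big(N^\eps(\theta+\omega)+N^{-1/2-c}\big).
\]
\item In regime I with $\lambda>d/2$, for every $t\le T$,
\[
 \E\bigg|\mathcal R_t(\phi)+\frac{\kappa^2}4\|V^1\|_{L^2}^2\,\theta\int_0^t\la u(s)^2,\Delta T^t_\phi(s)\ra\dd s\bigg|=o(\theta+N^{-1/2}).
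\]
\item If $\liminf\sqrt N(\theta+\omega)>0$, then for every sufficiently small $t>0$ there is $c_t>0$ such that $\Prob\big(\mathcal R_t(\phi_*)\le-c_t(\theta+\omega)\big)\to1$.
\end{enumerate}
\end{theorem}

Part (ii) says that close pairs act like an additional term $-\frac{\kappa^2}4\|V^1\|_{L^2}^2\theta\,\Delta(u^2)$ in the mean-field equation, for either sign of $\kappa$. On the critical curve $\beta(2\lambda-d)=1/2$ in regime I, the limit at each time is thus a Gaussian with an explicit mean.

\begin{corollary}[Repulsive gas without cutoff]\label{cor}
Let $d\ge3$, $0<\lambda<d$, and $\kappa<0$, and let (A3) hold. Consider \eqref{1.X} with $K=\kappa\na\Phi$, the term $j=i$ being omitted. The central limit theorem holds for $\sqrt N(\mu-u)$ if and only if $\lambda<2d/3$. In particular, it holds for the Coulomb gas if and only if $d\le5$.
\end{corollary}

\begin{remark}[Limitations]\rm
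We do not decide regime III for $d=3$, $\lambda\ge2$, where we expect the central limit theorem to fail. Our initial densities are smoother and decay faster than those in \cite{CHJ}. We do not recover the rate of convergence obtained in \cite{WZ} for $\lambda<d/2$.
\end{remark}

Section~\ref{sec.ideas} outlines the argument and fixes the notation. Sections~\ref{sec.close} and~\ref{sec.law} contain the a priori estimates, and Section~\ref{sec.quad} the estimate of $Q$. The positive statements are proved in Section~\ref{sec.fluct} and the negative ones in Section~\ref{sec.fail}. The appendices contain the proof of Corollary~\ref{cor} and the PDE estimates.

\section{Ideas of the proofs}\label{sec.ideas}

\subsection{Outline}

Since $K$ is odd, a pair at distance $|z|$ acts on a smooth symmetric observable only through its \emph{stress} $|z||K(z)|/N$, multiplied by second derivatives. A small stress is therefore a small perturbation of the diffusion, even if the force itself is very large. In regime I, the stress of every pair is small. In regime II, it is small on time average. In regime III, bound pairs carry a stress of order one, but they are rare. In each case we obtain a law of large numbers at all scales above the interparticle distance.

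This alone bounds $Q$ by $N^{\lambda/d-1}+\omega$, which is too weak for $\lambda\ge d/2$. To go further, we apply It\^o's formula to $Q$ itself. This produces an explicit two-particle term, of size $\theta$, and a three-particle term, which is smaller. The sign of the two-particle term, or the stress of the bound pairs, yields the negative results.

\subsection{Notation}

In regime III with $\lambda\ge d-2$, we work on the shorter time interval
\begin{equation}\label{2.T}
 T=N^{-1-\eps_*}a^{2-d},\qquad\text{so that }\omega=N^{-\eps_*},
\end{equation}
with a small fixed $\eps_*>0$. We set
\[
 \ell=N^{-1/d},\qquad L=\max\{a,\ell\},\qquad\gamma=N^{-1}L^{-\lambda}+\omega,\qquad\Lambda(\rho)=(N\rho^d)^{-1/2}+\gamma.
\]
In all cases $\theta,\gamma\le CN^{-c}$ and $T\ge N^c\ell^2$. In regimes II and III, we have $a^{-\lambda}=N$, $a\le N^{-c}\ell$, and $\theta=Na^d=a^{d-\lambda}$.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. We write $Y\prec Z$ if $|Y|\le N^\eps Z$ w.o.p.\ for every $\eps>0$. Unless stated otherwise, such bounds hold simultaneously for all times, points, and scales. The drift in \eqref{1.X} is bounded by a power of $N$. Consequently, exceptional events do not contribute to the expectations below, and particle counts at fixed times extend to all times by a union bound over a grid of mesh $N^{-C}$.

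We write $X_{ij}=X_i-X_j$ and $P_v=e^{v\Delta}$, and we fix $0<\alpha<\min\{1,d-\lambda\}$. Let $\chi$ be a smooth, radial, nonincreasing cutoff that equals one on $B_{1/2}$ and is supported in $B_1$. We decompose $K=\sum_\rho K_\rho$ over dyadic scales $a\le\rho\le1$, where $K_a=K\chi(\cdot/a)$ and $K_1$ contains the tail. Each piece is odd and satisfies $|\mathrm D^jK_\rho|\le C_j\rho^{-\lambda-1-j}$. The only exception is $K_a$ when $\eta\ll a$; we call it the \emph{core}. By (A2), $|K(z)|\ge c|z|^{-\lambda-1}$ for $|z|\ge R_0\eta$, with a fixed $R_0\ge1$.

Finally, let $\mu^{(k)}=N^{-k}\sum\delta_{X_{i_1}}\otimes\dots\otimes\delta_{X_{i_k}}$, the sum being over distinct indices, and
\[
 \nu^{(k)}=\sum_{I\subset\{1,\dots,k\}}\mu^{(|I|)}(\dd x_I)\prod_{j\notin I}\big(-\bu(x_j)\dd x_j\big).
\]
Thus $\nu^{(2)}$ is $\nu\otimes\nu$ with its diagonal removed, and $Q(\psi)=\la\nu^{(2)},F^\psi\ra$.

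\section{Close encounters}\label{sec.close}

\subsection{A stopping time}

Fix a small $\eps>0$, a much smaller $\eps_0>0$, and a large integer $m$. Put $M=N^{\eps_0}$. The exponent in a factor $M^C$ never depends on these three parameters. In regimes II and III, let
\[
 a_1=M^{10/\lambda}a,\qquad a_2=M^5a_1,\qquad a_3=M^7a_2.
\]
In regime III, we join two particles by an edge from the first time at which they are within distance $a_1$. Simultaneous edges are added one at a time, in lexicographic order. The connected components are called \emph{clusters}, and a particle is \emph{free} as long as it is alone in its cluster. In regimes I and II, all particles are called free. Define
\[
 [\nu]_\rho=\sup_x\la x\ra^{d+1}|P_{\rho^2}\nu(x)|,\qquad\hat\Lambda(\rho)=N^\eps(N\rho^d)^{-1/2}+N^{3\eps}\gamma.
\]
Let $\tau$ be the first time in $[0,T]$ at which one of the following conditions fails, with $\tau=\infty$ if there is none.
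\begin{itemize}
\item[(S1)] $[\nu_t]_\rho<\hat\Lambda(\rho)$ for all $\rho\in[\ell,1]$.
\item[(S2)] Every closed ball of radius $\ell$ contains at most $M$ particles.
\item[(S3)] In regime III, every cluster has at most $m$ particles. If $\beta\lambda=1$ and $\kappa>0$, every closed ball of radius $Ma_3$ contains at most $m$ particles.
\end{itemize}
In this section, all time intervals are intersected with $[0,\tau)$. There we have $|X_i|\le N$, and $P_{\rho^2}\mu\le C$ for $\rho\ge\ell_*:=N^{2\eps/d}\ell$. The total force exerted on a point by the particles at distance at least $\rho\ge\ell$ is at most $CM/\rho$.

In regimes II and III, let $K^c=K\chi(\cdot/a_1)$ and $s_i=N^{-1}\sum_j|X_{ij}||K^c(X_{ij})|$. In regime I, let $s_i=0$. Since $N^{-1}a_1^{-\lambda}=M^{-10}$, condition (S2) gives
\begin{equation}\label{3.outer}
 \frac1N\sum_j|(K-K^c)(X_{ij})|\le\frac1{a_2},\qquad\frac1N\sum_{|X_{ij}|\le\ell}|X_{ij}||(K-K^c)(X_{ij})|\le CM^{-9}.
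\end{equation}

\subsection{A convexity estimate}

\begin{lemma}[Stress and displacement]\label{lem.core}
In regimes II and III, let $J$ be a deterministic interval. The following statements hold w.o.p.\ for all $i$.
\begin{enumerate}[\rm(i)]
\item If $|J|\le a_2^2$, then $\int_Js_i\,\dd t\le M^{-1}a_2^2$ in regime II and $\int_Js_i\,\dd t\le M^3a_2^2$ in regime III.
\item If $a_2^2\le|J|\le M^{-20}\ell^2$, the oscillation of $X_i$ on $J$ is at most $M^7|J|^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em Step 1: Stress in a ball.} Let $|J|\le a_2^2$. Choose a smooth radial function $A$ that equals $(a_1^2+|z|^2)^{1/2}$ for $|z|\le a_2$, is constant for $|z|\ge2a_2$, and satisfies $|\mathrm D^jA|\le Ca_2^{1-j}$ in between. Let $x_0$ belong to a lattice of mesh $\ell/(10d)$, and put
\[
 g(x,y)=\chi\Big(\frac{x-x_0}{2\ell}\Big)\chi\Big(\frac{y-x_0}{2\ell}\Big)A(x-y),\qquad\Psi=\sum_{i,j}g(X_i,X_j).
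\]
Then $|\Psi|\le CM^2a_2$ and $\mathrm D_x^2g\ge-C/a_2$. The contribution of $K^c$ to the drift of $\Psi$ is
\[
 \Sigma=\frac1N\sum_{i,j,k}\big(\na_xg(X_i,X_j)-\na_xg(X_k,X_j)\big)\cdot K^c(X_{ik}).
\]
The vector $K^c(z)$ points in the direction $-\operatorname{sgn}(\kappa)z$. We keep the terms with $j=k$ and $X_i\in B_{\ell/2}(x_0)$, and we use the lower bound on $\mathrm D^2_xg$ for all others. This gives
\[
 -\operatorname{sgn}(\kappa)\Sigma\ge\frac c{a_1}\sum_{X_i\in B_{\ell/2}(x_0)}s_i-\frac{CM}{a_2}\sum_{X_i\in B_{3\ell}(x_0)}s_i.
\]
The second-order It\^o term lies between $-CM^2/a_2$ and $CM^2/a_1$. By \eqref{3.outer}, the remaining drift is at most $CM^2/a_2$. The martingale has quadratic variation at most $CM^3a_2^2$, so it is bounded by $M^2a_2$ w.o.p. Only polynomially many $x_0$ matter. Let $Y$ be the maximum over $x_0$ of $\int_J\sum_{X_i\in B_{\ell/2}(x_0)}s_i\,\dd t$. Since $M/a_2\ll1/a_1$, the negative term above can be absorbed, and we obtain
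\begin{equation}\label{3.Y}
 Y\le CM^2a_1a_2=CM^{-3}a_2^2\quad\text{if }\kappa<0,\qquad Y\le CM^2a_2^2\quad\text{if }\kappa>0.
\end{equation}

{\em Step 2: Displacement.} Let $h=|J|$ be as in (ii) and $R=M^4\sqrt h$. Let $y$ be a point of a lattice of mesh $R/(10d)$ such that $B_{2R}(y)$ contains no particle at the beginning of $J$. Apply It\^o's formula to $\sum_i\chi((X_i-y)/2R)$ and symmetrize the forces between particles at distance at most $\ell$. By \eqref{3.outer} and \eqref{3.Y}, this sum changes on $J$ by at most
\[
 CM^2\frac h{R^2}+CM^2\frac h{R\ell}+M^2\frac{\sqrt h}R<1\qquad\text{w.o.p.}
\]
So no particle enters $B_R(y)$. On the other hand, a path of diameter $M^2R\ll\ell$ cannot be covered by $M$ balls of radius $3R$. By (S2), it passes through one of these balls $B_R(y)$. This proves (ii). Together with \eqref{3.Y}, it also proves (i), except when $\beta\lambda=1$ and $\kappa>0$.

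{\em Step 3: The case $\beta\lambda=1$, $\kappa>0$.} At the beginning of $J$, group the particles into chains with steps of length at most $3a_3$. By (S3), each group has at most $m$ particles. By (ii), different groups do not interact through $K^c$ during $J$. By \eqref{3.outer}, the Girsanov density that removes the force $K-K^c$ from one group has bounded second moment. What remains is a diffusion in dimension $n\le dm$ with generator $w^{-1}\diver(w\na\,\cdot)$. Here $C_m^{-1}\le w\le C_m$, because $V^\eta\le CN$.

Such a diffusion has a transition density bounded by $Cs^{-n/2}e^{-|x-y|^2/Cs}$, where $C$ depends only on $n$ and $C_m$ \cite{SC}. Since $d\ge3$, the expected time spent in $\{|X_{ij}|\le a_1\}$ is at most $Ca_1^2$, from any starting point. By Khasminskii's lemma, this time is at most $Ma_1^2$ w.o.p. As $|z||K(z)|\le CN$, we get $\int_Js_i\,\dd t\le CMa_1^2\le M^{-1}a_2^2$.
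\end{proof}

\begin{lemma}[Confinement]\label{lem.conf}
In all regimes, $\max_i|X_i|\le M^2$ on $[0,\tau)$ w.o.p.
\end{lemma}

\begin{proof}
Let $y_q=\sup_t\E\la\mu_{t\wedge\tau},\la x\ra^q\ra$ for even $q$. After symmetrization, the drift of $\la\mu,\la x\ra^q\ra$ is at most $C_qN^{-1}\sum_i\la X_i\ra^{q-2}(M+s_i)$. Lemma~\ref{lem.core} yields $y_q\le C_q(1+M^3y_{q-2})$. Hence $y_q\le C_qM^{3q/2}$, and Markov's inequality with large $q$ concludes the proof.
\end{proof}

\subsection{Counting pairs and triples}

Let $\rho_0=\min\{a,\ell\}$ in regime I and $\rho_0=a_3$ otherwise.

\begin{lemma}[Counting]\label{lem.count}
Let $t<\tau$ and $\rho_0\le\rho'\le\rho\le\ell\le R\le1$. In any ball of radius $R$, the number of particles is $\prec NR^d$. The numbers of pairs with $|X_{ij}|\le\rho$ and of triples with $|X_{ij}|\le\rho$, $|X_{ik}|\le\rho'$ are, respectively,
\[
 \prec1+N^2R^d\rho^d+M^CN\omega R^d\qquad\text{and}\qquad\prec1+N^3R^d\rho^d\rho'^d+M^CN\omega R^d.
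\]
For every $D$, the probability that (S3) fails at time $\tau$ is $O(N^{-D})$ if $m$ is large enough.
\end{lemma}

\begin{proof}
We first show that, for fixed $k$ and every union $U\subset\R^{dk}$ of grid cubes of side $\rho_0$,
\begin{equation}\label{3.dens}
 \Prob\big(t<\tau,\ \text{particles }1,\dots,k\text{ are free at time }t,\ (X_1,\dots,X_k)(t)\in U\big)\prec|U|.
\end{equation}

{\em Step 1: Regimes I and II.} Let $G_v$ be the heat kernel on $\R^{dk}$. Let $A$ be the supremum of $\E[1_{t<\tau}\la\mu_t^{(k)},G_{\rho^2}(\cdot-y)\ra]$ over $t$, $y$, and $\rho\ge\rho_0$. It is finite, and it suffices to bound it uniformly in $N$. For $\rho\ge\ell_*$, the expectation is bounded by (S1). For $\rho<\ell_*$, apply It\^o's formula on $[t_0,t]$, $t_0=(t-\ell_*^2)_+$, to
\[
 \Psi=\la\mu_s^{(k)},G_{\varrho^2}(\cdot-y)\ra,\qquad\varrho^2=\rho^2+t-s.
\]
The term at time $t_0$ is bounded, by (S1) if $t_0>0$ and by $\|u_0\|_\infty^k$ otherwise. Let $\Psi_i^*$ be the part of $\la\mu^{(k)},G_{2\varrho^2}(\cdot-y)\ra$ that comes from the tuples containing $i$. Then
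\begin{equation}\label{3.swap}
 |\na_i\Psi|\le C\varrho^{-1}\Psi_i^*,\qquad|(\na_i-\na_j)\Psi|\le C\varrho^{-2}|X_{ij}|(\Psi_i^*+\Psi_j^*).
\end{equation}
For $|X_{ij}|>\varrho$, the second bound follows from the first. For $|X_{ij}|\le\varrho$, note that $\na_j\Psi$ equals $\na_i\Psi$ evaluated at the configuration with $X_i$ and $X_j$ exchanged, and use the mean-value theorem.

We use the second bound for the pairs at distance at most $\sqrt{\ell_*}$, whose total stress on particle $i$ is at most $CM^{-1}+s_i$. We use the first bound for the other pairs. To handle $s_i$, divide $[t_0,t]$ into intervals of length at most $a_2^2$. On each of them, Lemma~\ref{lem.core} bounds $\int s_i$ and the displacements, so $\Psi_i^*$ is dominated by its initial value with a wider Gaussian. Altogether,
\[
 A\le C+CA\big(M^{-1}\log N+M\sqrt{\ell_*}\big),
\]
and hence $A\le C$.

{\em Step 2: A change of measure in regime III.} Let $I$ be a set of $k$ tagged particles. Under the measure $\Q$, tagged and untagged particles do not interact. Two tagged particles interact if and only if they belong to the same cluster of the tagged system. The untagged particles interact as before. Let $\tau_I$ be the time of the first edge between $I$ and its complement. We claim that, for every $p>1$ and every event $E$ determined at time $\tau\wedge\tau_I$,
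\begin{equation}\label{3.gir}
 \Prob(E)\le C_{k,p}\,\Q(E)^{1-1/p}.
\end{equation}

Before $\tau\wedge\tau_I$, the forces that have been removed act at distances at least $a_1$. By (S2) and the Cauchy--Schwarz inequality, the squared difference of the two drifts is at most
\[
 C_k(B^2+Z),\qquad Z=MN^{-2}\sum_{i\in I}\ \sum_{j\notin\text{cluster of }i}|X_{ij}|^{-2\lambda-2}1_{a_1\le|X_{ij}|\le\ell}.
\]
Here $B$ bounds the force from distances larger than $\ell$. If $\lambda<d-1$, then $B\le C$ by (S1) and (S2). Otherwise $B\le CM\ell^{d-1-\lambda}\log N$, and $T\ell^{2(d-1-\lambda)}\le N^{-\eps_*}$ by \eqref{2.T}, because
\[
 \frac{d-2}\lambda-1+\frac{2(\lambda+1-d)}d=\frac{(2\lambda-d+2)(\lambda-d)}{d\lambda}<0.
\]
In both cases, $B^2T\le C$.

Under $\Q$, until its next merger, the center of mass of a tagged cluster is a Brownian motion. It is independent of the relative positions within the cluster and of all other particles. Moreover, (S2) is inherited by the particles outside the cluster. Therefore, a time $v$ after any given instant, the conditional expected number of outside particles within distance $r\le\ell$ of $X_i$ is at most $CM\big((r/(r+\sqrt v))^d+Nr^d\big)$. Here we count only until the next merger and while (S2) holds. There are fewer than $k$ mergers. Integrating in $v$, we see that the conditional expectation of the future integral of $Z$ is at most
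\[
 C_kM^2\sum_{r\ge a_1}\big((N^{-1}r^{-\lambda})^2+N^{-1}r^{-\lambda}\,Tr^{d-2-\lambda}\big)\le C_kM^{-8}\log N.
\]
The sum is over dyadic $r\le\ell$, and we used $Tr^{d-2-\lambda}\le C$. By Khasminskii's lemma, all exponential moments of $\int Z\,\dd t$ are bounded. Girsanov's theorem and H\"older's inequality give \eqref{3.gir}. For $k$ free particles, which are independent Brownian motions under $\Q$, this proves \eqref{3.dens}.

{\em Step 3: Clusters in regime III.} The tagged dynamics is translation invariant. Fix the initial position of one tagged particle and give the others Lebesgue measure. Let $\alpha_k$ be the measure of the event that the $k$ particles have formed one cluster by time $T$, while their oscillations on the intervals $[na_2^2,(n+1)a_2^2]$ have been at most $a_3$ up to that moment. By Lemma~\ref{lem.core}, this restriction holds w.o.p.\ under $\Prob$.

The last edge joins two clusters that have evolved independently. Given their paths up to translation, the relative translations for which they can meet have volume at most $C_kTa_2^{-2}a_3^d=C_kM^C\omega/N$. Since $\alpha_1=1$, induction gives
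\[
 \alpha_k\le C_k(M^C\omega/N)^{k-1}.
\]
The first cluster that violates (S3) has between $m+1$ and $2m$ particles. By \eqref{3.gir}, such a cluster occurs with probability at most $C_mN^2(M^C\omega)^m+O(N^{-D})$.

Next, let $I_1,\dots,I_n$ be disjoint index sets. The $\Q$-probability that they are clusters at time $t$, obey the oscillation bound, and meet a given ball of radius $R$ is at most $C\prod_l\alpha_{|I_l|}R^d$. We sum over the sets and use \eqref{3.gir} with large $p$ to bound factorial moments. At every fixed $t$, on $\{t<\tau\}$, we obtain
\begin{equation}\label{3.nonfree}
\begin{gathered}
 \#\{\text{non-free particles in the ball}\}\prec1+M^CN\omega R^d,\\
 \E\big[1_{t<\tau}\#\{\text{particles in clusters of size}\ge3\}\big]\le M^CN\omega^2.
\end{gathered}
\end{equation}

{\em Step 4: Conclusion.} Consider the $n$th moment of the number of free particles, pairs, or triples in the ball. It is a sum over the ways of gluing $n$ copies of the pattern. In each connected component, fix one copy. Every further particle lies within distance $\ell$ of a previous one and, by \eqref{3.dens}, costs a factor $CN\ell^d=C$. So the moment is $\prec(1+y)^n$, where $y$ equals $NR^d$, $N^2R^d\rho^d$, or $N^3R^d\rho^d\rho'^d$. With \eqref{3.nonfree}, this proves the first assertion. In particular, each particle has $\prec1$ neighbors within distance $\ell$. The pairs and triples that contain a non-free particle are therefore controlled by \eqref{3.nonfree}.

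If $\beta\lambda=1$ and $\kappa>0$, then \eqref{3.dens} and Lemma~\ref{lem.conf} show that (S3) fails with probability at most $C_mN^C(N(Ma_3)^d)^m+O(N^{-D})$. This finishes the proof.
\end{proof}

\section{Local law of large numbers}\label{sec.law}

Define $\|f\|_\rho=\sum_{j\le2d+2}\rho^j\int|\mathrm D^jf(y)|\la y\ra^{-d-1}\dd y$.

\begin{proposition}[A priori estimates]\label{prop.law}
For every $D$, we have $\Prob(\tau\le T)=O(N^{-D})$ if $m$ is large. On $[0,T]$, the following bounds hold.
\begin{itemize}
\item[(P1)] $\max_i|X_i|\prec1$.
\item[(P2)] $|\la\nu,f\ra|\prec\Lambda(\rho)\|f\|_\rho$ for $\ell\le\rho\le1$, simultaneously for all smooth $f$.
\item[(P3)] Every ball of radius $\ell$ contains $\prec1$ particles. For $a\le\rho'\le\rho\le\ell$,
\begin{align*}
 \mu^{(2)}(|x-y|\le\rho)&\prec\rho^d+\omega N^{-1}+N^{-2},\\
 \mu^{(3)}(|x-y|\le\rho,\ |x-w|\le\rho')&\prec\rho^d\rho'^d+\omega N^{-2}+N^{-3}.
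\end{align*}
\item[(P4)] In regimes II and III, on every interval $J$ of length $a^2$, the oscillation of $X_i$ is $\prec a$, and $\int_J|X_{ij}||K_a(X_{ij})|\dd t\prec a^{2-\lambda}$.
\end{itemize}
\end{proposition}

\begin{proof}
At time zero, (S1) and (S2) hold w.o.p.\ by Bernstein's inequality and the decay of $u_0$. By Lemma~\ref{lem.count}, it remains to show that (S1) holds with room to spare before $\tau$. Put
\[
 \mathfrak a(t)=N^{-\eps}+\sup_{\ell\le\rho\le1}[\nu_t]_\rho/\hat\Lambda(\rho).
\]

{\em Step 1: General test functions.} For $\rho'<\ell$, positivity gives $P_{\rho'^2}\mu\le(\ell/\rho')^dP_{\ell^2}\mu$. Hence $[\nu]_{\rho'}\le C(\rho/\rho')^d\mathfrak a\hat\Lambda(\rho)$ whenever $0<\rho'\le\rho$ and $\rho\in[\ell,1]$. Taylor's formula reads
\[
 f=\sum_{j\le d}\frac{(-\rho^2\Delta)^j}{j!}P_{\rho^2}f+\frac1{d!}\int_0^{\rho^2}v^d(-\Delta)^{d+1}P_vf\,\dd v.
\]
Moving the heat semigroup onto $\nu$, we find that
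\begin{equation}\label{4.test}
 |\la\nu,f\ra|\le C\mathfrak a\hat\Lambda(\rho)\|f\|_\rho.
\end{equation}

{\em Step 2: Linear terms and noise.} Fix $t<\tau$, $x$, and $\rho\in[\ell,1]$. In \eqref{1.ito}, let $\psi$ be the heat kernel centered at $x$ at time $\varrho^2=\rho^2+t-s$. Scales larger than one are treated as scale one. All bounds below are multiplied by $\la x\ra^{-d-1}$. For the terms estimated by counting particles, this weight costs a factor $M^C$, by Lemma~\ref{lem.conf} and the Gaussian tails of $\psi$.

The initial term is at most $M^C(N\rho^d)^{-1/2}$ w.o.p., by Bernstein's inequality. The martingale has quadratic variation at most $CM(N\rho^d)^{-1}$ and obeys the same bound. Uniformity in $(x,t+\rho^2)$ follows from the Burkholder--Davis--Gundy inequality with a large exponent and Sobolev's embedding.

Split $K$ at distance $\varrho$ and use its oddness on the inner part. This gives
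\[
 \|b\cdot\na\psi-K*(\bu\na\psi)\|_\varrho\le C\varrho^{\alpha-2}\la x\ra^{-d-1}.
\]
By \eqref{4.test}, the linear terms contribute at most $C\hat\Lambda(\rho)\int_0^t(t-s)^{\alpha/2-1}\mathfrak a(s)\dd s$.

{\em Step 3: The quadratic term.} Consider first a piece $K_r$ with $r\ge L$. If $r\le\varrho$, we apply \eqref{4.test} at scale $r$ in both variables of $F^\psi$. If $r>\varrho$, we use the form $\la\nu,\na\psi\cdot K_r*\nu\ra$. The resulting bounds are, respectively,
\[
 C\varrho^{-2}r^{d-\lambda}\hat\Lambda(r)^2\qquad\text{and}\qquad C\varrho^{-2}\hat\Lambda(\varrho)\,r^{d-\lambda}\hat\Lambda(r).
\]
For small $\eps$, we have $r^{d-\lambda}\hat\Lambda(r)^2\le CN^{2\eps}\gamma$ and $r^{d-\lambda}\hat\Lambda(r)\le N^{-\eps}$. So both bounds are at most $C\varrho^{-2}N^{-\eps}\hat\Lambda(\rho)$.

If $a<\ell$, the distances below $\ell$ are estimated in absolute value. The terms containing $\bu$ are at most $CM\varrho^{-2}\ell^{d-\lambda}$. By Lemma~\ref{lem.count} in balls of radius $\varrho$, the pairs at distance $r\in[\rho_0,\ell]$ contribute at most
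\[
 M^C\varrho^{-2}r^{-\lambda}\big(r^d+\omega N^{-1}+N^{-2}\varrho^{-d}\big)\le M^C\varrho^{-2}\big(\gamma+(N\varrho^d)^{-1}\big).
\]
In regime I, this includes the distances below $\rho_0$. In the other regimes, use Lemma~\ref{lem.core} on intervals of length $a_2^2$. A pair that comes within distance $\rho_0$ is within distance $3a_3$ on the whole interval, and its average stress is at most $CM^3$. Since $Na^d\le\gamma$, the same bound follows.

{\em Step 4: End of the proof.} There are $O(\log N)$ scales, and $\int\varrho^{-2}\dd s\le C\log N$. As $\eps_0\ll\eps$, we conclude that w.o.p.
\[
 \mathfrak a(t)\le N^{-\eps/2}+C\int_0^t(t-s)^{\alpha/2-1}\mathfrak a(s)\dd s\qquad\text{for }t<\tau.
\]
Gronwall's lemma gives $\mathfrak a\le CN^{-\eps/2}$, which proves the bound on $\Prob(\tau\le T)$. Since $\eps$ and $\eps_0$ can be taken arbitrarily small, (P1)--(P4) follow from \eqref{4.test} and Lemmas~\ref{lem.core}--\ref{lem.count}.
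\end{proof}

By (P1) and the decay of $\bu$, polynomial factors in the space variables cost only a factor $\prec1$. From now on, we allow such factors in all kernels without mentioning them. Summing (P3) and (P4) over scales, we obtain for $a\le\rho\le1$ that
\begin{equation}\label{4.stress}
 \la\mu^{(2)},|x-y||K(x-y)|1_{|x-y|\le\rho}\ra\prec\rho^{d-\lambda}+\omega+N^{-1}.
\end{equation}
Here and below, bounds that involve the core are meant after averaging in time over intervals of length $a^2$. They will only be used in time integrals whose weights vary on that scale or more slowly. By (P4), the function $|z||K_a(z)|$ may then be counted like $a^{-\lambda}1_{|z|\le a}$.

\begin{lemma}[Statistics at the interparticle distance]\label{lem.poi}
Let $a\le\ell$ and $k\le3$. There are $c_0,C>0$ with the following property for all small $c>0$. If $H(x_1,\dots,x_k)$ is supported on configurations of diameter at most $N^c\ell$, and $|\mathrm D^jH|\le C_jN^{k-1}(N^{-c}\ell)^{-j}$ for all $j$, then
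\[
 \sup_{t\le T}\E|\la\mu_t^{(k)}-\bu(t)^{\otimes k},H\ra|=O(N^{-c_0+Cc}).
\]
\end{lemma}

\begin{proof}
We may assume that $H$ is symmetric. Let $h=(N^{c'}\ell)^2$ with a small fixed $c'>0$, and let $A$ denote factors $N^{C(c+c')}$. Apply It\^o's formula on $[t_0,t]$, $t_0=(t-h)_+$, to $\Psi=\la\mu_s^{(k)},P_{t-s}H\ra$. By (P3) and the exchange argument in \eqref{3.swap},
\[
 |\na_i\Psi|\prec A/(N\ell),\qquad|(\na_i-\na_j)\Psi|\prec A|X_{ij}|/(N\ell^2).
\]
By \eqref{4.stress}, the forces at distance at most $\sqrt\ell$ contribute $\prec A(\ell^{(d-\lambda)/2}+\gamma)$. The other forces contribute $\prec A\sqrt\ell$, and the martingale $\prec AN^{-1/2}$. The quantity $\la\bu^{\otimes k},P_{t-s}H\ra$ changes by at most $A\ell$.

If $t_0=0$, the initial difference is $O(AN^{-1/2})$ in $L^2(\Omega)$ by independence. If $t_0>0$, we move $P_h$ onto the measures. By (P2), the initial difference is then $\prec N^{Cc}\Lambda(\sqrt h)$; the diagonal terms are $\prec N^{Cc}(Nh^{d/2})^{-1}$. It remains to choose $c'$ small.
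\end{proof}

\section{Estimate of the quadratic term}\label{sec.quad}

Put $\Theta=N^{-1/2}+\theta+\omega$. We call a random variable \emph{negligible} if its first absolute moment is $O(N^{-c}\Theta)$ for some $c>0$. Let $r=a$ in regimes I and II. In regime III, let $r=N^{c_*}a$, with $c_*>0$ so small that $r\le\ell$ and $r^{d-\lambda}\le N^{-c}\omega$. This is possible since $\theta/\omega=a^2/T$. In all regimes, $\omega N^{-1}r^{-\lambda}$ is negligible.

\subsection{Preliminary bounds}

Let $a\le\rho\le1$. Let $F(x,y)$ be a possibly random kernel with $|\mathrm D^jF|\le C_j\rho^{-\lambda-j}$, supported in $|x-y|\le C\rho$. For $\rho=1$, we drop the support condition. If $\rho\ge\ell$, two applications of (P2) give
\begin{equation}\label{5.pair}
 |\la\nu^{(2)},F\ra|\prec\rho^{d-\lambda}\Lambda(\rho)^2+N^{-1}\rho^{-\lambda}.
\end{equation}
If $\rho<\ell$, we use absolute values and (P3). In both cases, $|\la\nu^{(2)},F\ra|\prec\gamma$. Define
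\[
 \gamma_1=\max_{L\le\rho\le1}\rho^{d-\lambda}\Lambda(\rho)\le N^{-1/2}\max\{1,L^{d/2-\lambda}\}+\gamma.
\]
Then $\gamma\le\gamma_1\le CN^{-c}$. Expanding the product, we see that $\gamma\gamma_1$ is, up to negligible terms, at most a constant times
\begin{equation}\label{5.key}
 N^{-1}L^{d-2\lambda}(NL^d)^{-1/2}.
\end{equation}
If $a>\ell$, this equals $\theta(Na^d)^{-1/2}$. If $a\le\ell$, it equals $\theta(a/\ell)^{2\lambda-d}$, and it is at most $N^{-1}$ when $\lambda\le d/2$. Hence \emph{$\gamma\gamma_1$ is always $O(\Theta)$, and it is negligible unless $\beta=1/d$ and $\theta\ge N^{-1/2}$}.

\begin{lemma}[Three-particle kernels]\label{lem.three}
Let $a\le\rho'\le\rho\le1$ and $\rho\ge r$. Let $H(x,w,y)$ be symmetric in $(x,w)$ and supported in $|x-w|\le C\rho'$, $|x-y|\le C\rho$. Assume that $|\mathrm D_{x,w}^i\mathrm D_y^jH|\le C_{ij}\rho'^{-\lambda-i}\rho^{-\lambda-j}$. Then
\[
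 |\la\nu^{(3)},H\ra|\prec\gamma\gamma_1+\omega N^{-1}r^{-\lambda}+N^{-1}.
\]
The same holds for $\rho'=a$ if only $|\mathrm D_y^jH|\le C_j|x-w||K_a(x-w)|\rho^{-\lambda-j}$.
\end{lemma}

\begin{proof}
If $\rho\ge\ell$, we use the identity
\[
 \la\nu^{(3)},H\ra=\big\la\nu^{(2)},\la\nu,H(x,w,\cdot)\ra\big\ra-\frac2N\la\nu^{(2)}+\bu\otimes\nu,H(x,w,x)\ra.
\]
By (P2), the inner bracket in the first term is $\rho^{d-\lambda}\Lambda(\rho)$ times a pair kernel of scale $\rho'$. So the first term is $\prec\gamma\gamma_1$. The second term is $\prec N^{-1}\rho^{-\lambda}\gamma_1\le\gamma\gamma_1$. If $\rho<\ell$, we take absolute values. By (P3), the term with $\mu^{(3)}$ is
\[
 \prec(\rho\rho')^{-\lambda}(\rho^d\rho'^d+\omega N^{-2}+N^{-3})\le\gamma^2+\omega N^{-1}r^{-\lambda}+N^{-1}.
\]
The terms containing $\bu$ are $\prec\ell^{d-\lambda}\gamma\le\gamma^2$. For the core, only absolute values in $(x,w)$ have been used.
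\end{proof}

\subsection{Evolution of two-particle statistics}

Write $z=x-y$ and $\bar x=(x+y)/2$. A \emph{bump of scale} $\rho<1$ is a deterministic symmetric kernel with
\[
 |\mathrm D_{\bar x}^i\mathrm D_z^jF|\le C_{ijn}\,\rho^{-\lambda-j}(1+|z|/\rho)^{-n}\qquad\text{for all }i,j,n.
\]
For $\rho=1$, no decay in $z$ is required. A bump is a sum of compactly supported bumps of scales $2^j\rho$ with rapidly decreasing coefficients, so the preceding bounds apply to it. The kernel $F_v=e^{2v\Delta_z}F$ is a bump of scale $\varrho=\rho+\sqrt v$. Let $\rho_1=N^{-1/(4d)}$, $h=\rho_1^2$, and $t_0=(t-h)_+$. For $\rho\le\rho_1$, define
\[
 \mathcal D_t(F)=\frac2N\int_{t_0}^t\la\mu_s^{(2)},K(z)\cdot\na_zF_{t-s}\ra\dd s,
\]
and let $\mathcal D_t(F)=0$ for $\rho>\rho_1$.

\begin{proposition}[Two-particle estimate]\label{prop.two}
Uniformly in $t\le T$ and over bumps $F$ of scale $\rho\in[r,1]$ with given constants, $\la\nu_t^{(2)},F\ra-\mathcal D_t(F)$ is negligible, and
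\begin{equation}\label{5.D}
 \mathcal D_t(F)\prec\theta+N^{-1}+\omega N^{-1}r^{-\lambda}.
\end{equation}
\end{proposition}

\begin{proof}
Since $F_v$ is even in $z$, we have $|\na_zF_v|\le C|z|\varrho^{-\lambda-2}(1+|z|/\varrho)^{-n}$. Thus \eqref{5.D} follows from \eqref{4.stress} and $\int_0^h\varrho^{-2}\dd v\le C\log N$. If $\rho\ge\rho_1$, then \eqref{5.pair} gives $|\la\nu^{(2)},F\ra|\prec N^{-3/4}+\gamma^2$. So let $\rho\le\rho_1$.

{\em Step 1: It\^o's formula.} For a symmetric kernel $F$, put $H[F](x,y,w)=\na_xF(x,y)\cdot K(x-w)$. The forces acting on the first variable contribute to the drift of $\la\nu^{(2)},F\ra$ the amount
\begin{align*}
 &\la\nu^{(2)},b(x)\cdot\na_xF\ra+\la(\mu^{(2)}-\mu\otimes\bu)\otimes\nu,H[F]\ra\\
 &\quad=\la\nu^{(2)},b(x)\cdot\na_xF\ra+\frac1N\la\mu^{(2)},K\cdot\na_zF\ra+\la\bu\otimes\nu^{(2)}+\nu^{(3)},H[F]\ra.
\end{align*}
Here we used $K(0)=0$ and the antisymmetry of $K\cdot\na_{\bar x}F$. Since $\Delta_x+\Delta_y=2\Delta_z+\frac12\Delta_{\bar x}$, we obtain
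\begin{equation}\label{5.ito}
 \la\nu_t^{(2)},F\ra-\mathcal D_t(F)=\la\nu_{t_0}^{(2)},F_{t-t_0}\ra+\mathcal M+\int_{t_0}^t\big(\la\nu_s^{(2)},\mathcal AF_{t-s}\ra+2\la\nu_s^{(3)},H[F_{t-s}]\ra\big)\dd s.
\end{equation}
Here $\mathcal M$ is the martingale term, and $\mathcal AF$ is the symmetrization of
\[
 \tfrac12\Delta_{\bar x}F+2b(x)\cdot\na_xF+2\int\bu(w)H[F](w,y,x)\dd w.
\]

{\em Step 2: Initial term and martingale.} If $t_0>0$, then $F_h$ has scale comparable to $\rho_1$, and the first term in \eqref{5.ito} is $\prec N^{-3/4}+\gamma^2$. If $t_0=0$, independence shows that its $L^2(\Omega)$ norm is $O(N^{-1}(1+a^{d/2-\lambda})\log N)$, which is negligible because $N^{-1}a^{d/2-\lambda}=(\theta/N)^{1/2}$. The quadratic variation of $\mathcal M$ is
\[
 \frac8{N^2}\sum_i\int_{t_0}^t\Big|\frac1N\sum_{j\ne i}\na_xF_{t-s}(X_i,X_j)-\la\bu,\na_xF_{t-s}(X_i,\cdot)\ra\Big|^2\dd s.
\]
The average of the integrand over $i$ is $\prec\varrho^{-2}\gamma_1^2$ if $\varrho\ge\ell$, by (P2). If $\varrho<\ell$, it is $\prec\varrho^{-2}(\gamma^2+\theta+\omega+N^{-1})$, by (P3). Hence $\E|\mathcal M|\le CN^{-1/2-c}$.

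{\em Step 3: Three-particle term.} Decompose $K$ into its pieces $K_{\rho'}$ and recall that $\nu^{(3)}$ is symmetric. If $\rho'\le\varrho$, we symmetrize in $(x,w)$, which gives the kernel
\[
 \tfrac12\big(\na_xF_v(x,y)-\na_xF_v(w,y)\big)\cdot K_{\rho'}(x-w).
\]
If $\rho'>\varrho$, we symmetrize in $(x,y)$, which gives
\[
 \tfrac12\na_zF_v\cdot\big(K_{\rho'}(x-w)-K_{\rho'}(y-w)\big)+\tfrac14\na_{\bar x}F_v\cdot\big(K_{\rho'}(x-w)+K_{\rho'}(y-w)\big).
\]
In both cases, we have $\varrho^{-2}$ times a kernel as in Lemma~\ref{lem.three}, with the two scales $\varrho$ and $\rho'$. So the three-particle term in \eqref{5.ito} is $\prec\gamma\gamma_1+\omega N^{-1}r^{-\lambda}+N^{-1}$.

{\em Step 4: Linear term.} The local part of $\mathcal AF_v$ is a bump of scale $\varrho$, because $\na_zF_v$ is multiplied by $b(x)-b(y)$. In the nonlocal part, a piece $K_{\rho'}$ with $\rho'\le\varrho$ gives $\varrho^{-2}\rho'^{d-\lambda}$ times a bump of scale $\varrho$, by oddness. A piece with $\rho'>\varrho$ gives $\varrho^{d-\lambda}\rho'^{-2}$ times a bump of scale $\rho'$, after an integration by parts in $w$. Thus $\mathcal AF_v$ is $\varrho^{\alpha-2}$ times a sum of $O(\log N)$ bumps, and $\int_0^h\varrho^{\alpha-2}\dd v\le C\rho_1^\alpha$.

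Suppose that $\E|\la\nu_t^{(2)},F\ra|=O(\mathfrak m)$ for all bounded families of bumps. Steps 1--3 show that the same holds with $N^\eps\Theta+\rho_1^{\alpha/2}\mathfrak m$ in place of $\mathfrak m$. Starting from a polynomial bound and iterating finitely many times, we reach $\mathfrak m=N^\eps\Theta$. The linear term in \eqref{5.ito} is then negligible. This proves the proposition whenever $\gamma\gamma_1$ is negligible.

{\em Step 5: The case $\beta=1/d$, $\theta\ge N^{-1/2}$.} Here we are in regime I, with $a=\ell$, $\lambda>d/2$, $\theta=\gamma^2$, and $\gamma_1\le2\gamma$. We have to gain a power of $N$ in the terms that were bounded by $\gamma^2$. These are the bumps of scale at least $\rho_1$ and the three-particle kernels. Let $\rho$ now denote the largest scale of such a term, and let $c>0$ be small.

The bound $\mathfrak m=N^\eps\Theta$ and \eqref{1.GR} give $\E|\la\nu_t,g\ra|\le C\gamma^{3/2}$, where $C$ involves a fixed number of derivatives of $g$. We expand in a Fourier series on a box of side $N^c$. It follows that there is a random variable $Y_t$ with $\E Y_t\le N^{Cc}\gamma^{3/2}$ that may replace $\Lambda(\rho)$ in (P2) for $\rho\ge N^{-c}$. This gives the gain for $\rho\ge N^{-c}$.

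If $N^c\ell\le\rho\le N^{-c}$, then $\rho^{d-\lambda}\Lambda(\rho)$ and $N^{-1}\rho^{-\lambda}$ are smaller than $\gamma$ by a power of $N$, which gives the gain as well. If $\rho\le N^c\ell$, the three-particle kernel has size $\ell^{-2\lambda}=N^2\theta$. The measure $\nu^{(3)}$ is a signed sum of the measures $(\mu^{(k)}-\bu^{\otimes k})\otimes\bu^{\otimes(3-k)}$, $k=1,2,3$. So Lemma~\ref{lem.poi} yields the bound $\theta N^{-c_0+Cc}$. This finishes the proof.
\end{proof}

\section{Fluctuations}\label{sec.fluct}

\subsection{Proof of Theorem~\ref{thm.err}(i)}

Let $\psi_s$ range over a bounded subset of $\mathcal E$. In regime I, the kernel $F^\psi$ is a sum of $O(\log N)$ bumps of scales in $[a,1]$. In regimes II and III, the same holds for $F^\psi(1-\chi(z/r))$, with scales in $[r,1]$. By \eqref{4.stress}, the remaining part contributes $\prec r^{d-\lambda}+\omega+N^{-1}$ in absolute value. Proposition~\ref{prop.two} therefore gives
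\begin{equation}\label{6.Q}
 \E\int_0^T|Q_s(\psi_s)|\dd s\le C_\eps\big(N^\eps(\theta+\omega)+N^{-1/2-c}\big).
\end{equation}
Since $\bar T^t_\phi(s)=\phi+\int_s^t\pa_{t'}\bar T^{t'}_\phi(s)\dd t'$, we have
\[
 \sup_{t\le T}|\mathcal R_t(\phi)|\le\int_0^T|Q_s(\phi)|\dd s+\int_0^T\int_0^{t'}|Q_s(\pa_{t'}\bar T^{t'}_\phi(s))|\dd s\,\dd t'.
\]
The claim follows from \eqref{6.Q} and Lemma~\ref{lem.pde}.

\subsection{The Gaussian part}\label{sec.gauss}

By (P2) and Lemma~\ref{lem.pde}, the brackets of the stochastic integrals in \eqref{1.GR} converge in probability to the deterministic integrals in \eqref{1.cov}. The martingale central limit theorem, applied conditionally on the initial positions, shows that these integrals are asymptotically Gaussian and independent of the initial data. The classical central limit theorem applies to $\la\mathcal F_0^N,\bar T^t_\phi(0)\ra$. So the finite-dimensional distributions of $\mathcal G$ converge to those of $\mathcal F$.

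By (P1) and (P2), $\E\la\mu_s,\la x\ra^q\ra$ is bounded for every $q$. As $\bar T^t_\phi$ is Lipschitz continuous in $t$, the Burkholder--Davis--Gundy inequality gives $\E|\mathcal G_t(\phi)-\mathcal G_{t'}(\phi)|^4\le C|t-t'|^2$. Hence $\mathcal G$ is tight and converges in law to $\mathcal F$.

Outside regime III, $\sqrt N\theta\to0$ is the condition in Theorem~\ref{thm.clt}(i). In regime III with $\lambda<d-2$, we have $\theta\ll\omega$, and $\sqrt N\omega\to0$ if and only if $\lambda<\frac23(d-2)$. These quantities are powers of $N$, so Theorem~\ref{thm.err}(i) proves the ``if'' parts of Theorem~\ref{thm.clt}.

\subsection{Proof of Theorem~\ref{thm.err}(ii)}

By part (i), we may assume that $\theta\ge N^{-1/2}$, so that $a\le\rho_1^2$. Let $\psi=\bar T^t_\phi(s)$ and $F=F^\psi\chi(z/\rho_1)$. We extend $\mathcal D_s$ linearly to sums of bumps. By Proposition~\ref{prop.two}, $Q_s(\psi)-\mathcal D_s(F)$ is negligible.

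We insert $\mu^{(2)}=\bu\otimes\bu+\nu\otimes\bu+\bu\otimes\nu+\nu^{(2)}$ into $\mathcal D_s(F)$. For each bump in $F$, the kernel $N^{-1}K\cdot\na_zF_v$ is $N^{-1}\varrho^{-\lambda-2}$ times a sum of bumps. Since $N^{-1}a^{-\lambda}\le N^{-c}$ in regime I, the term with $\nu^{(2)}$ is negligible. The mixed terms are $\prec\theta\Lambda(1)$ by (P2).

In the term with $\bu\otimes\bu$, we may replace the two densities by $\bu(s,\bar x)^2$, with a relative error $O(\rho_1)$. For $s\ge h$,
\[
 \frac2N\int_0^h\int K\cdot\na_zF_v\,\dd z\,\dd v=\frac\kappa N\int V^\eta(F-F_h)\dd z.
\]
The term with $F_h$ is $O(N^{-1}\rho_1^{-\lambda})$, and the times $s<h$ contribute $\prec h\theta$. Finally, $F^\psi=\frac12\mathrm D^2\psi(\bar x):z\otimes K+O(|z|^3|K|)$ and $\int V^\eta z\otimes\na V^\eta\dd z=-\frac12\|V^\eta\|_{L^2}^2\mathrm{Id}$. Therefore,
\[
 \frac\kappa N\int V^\eta F\,\dd z=-\frac{\kappa^2}{4N}\|V^\eta\|_{L^2}^2\Delta\psi(\bar x)+o(\theta).
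\]
Since $N^{-1}\|V^\eta\|_{L^2}^2=\theta\|V^1\|_{L^2}^2$, Lemma~\ref{lem.pde} finishes the proof.

\section{Failure of the central limit theorem}\label{sec.fail}

We prove Theorem~\ref{thm.err}(iii). Let $\psi=\bar T^t_{\phi_*}$. By Lemma~\ref{lem.pde}, $\mathrm D^2\psi-\mathrm{Id}$ and all its derivatives are $O(t)$. In regime I, the claim therefore follows from Theorem~\ref{thm.err}(ii).

\subsection{Regime II}

Here $\theta=Na^d\ge N^{-1/2}$. Put
\[
 \mathcal K=\tfrac12\big(\mathrm D^2\psi(s,\bar x):z\otimes K\big)\chi(z/\rho_1),\qquad f=\tfrac12|z||K|,\qquad\zeta=-\operatorname{sgn}\kappa.
\]
For $|z|\le\rho_1/2$, we have $\mathcal K=\zeta f(1+O(t))$. By Proposition~\ref{prop.two} and \eqref{4.stress}, we may replace $F^\psi$ by $\mathcal K$ in $\mathcal R_t$. Indeed, the Taylor remainder gains a factor $\rho_1^2$, and the scales above $\rho_1$ are negligible.

{\em Step 1: A comparison kernel.} Let $\chi_1\ge0$ be a fixed nonzero smooth radial function of $z/a$, supported in $2R_0a\le|z|\le3R_0a$. For small constants $\delta_2\ll\delta_1$, set
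\[
 F=\mathcal K-\delta_1N\chi_1+S,\qquad S=\begin{cases}(dN-\mathcal K)\,\chi(z/\delta_2a)&\text{if }\kappa<0,\\ \delta_2f\,\chi(z/4R_0a)&\text{if }\kappa>0.\end{cases}
\]
The kernel $F$ is a sum of bumps of scales in $[a,\rho_1]$. For $\kappa<0$ the core has been removed, and for $\kappa>0$ we have $\eta=a$. Moreover,
\begin{equation}\label{7.int}
 \int(\mathcal K-F)\dd z\ge(c\delta_1-C\delta_2)Na^d\ge c'\theta.
\end{equation}
Let $\Psi=\int_0^\infty F_v\dd v=\frac12(-\Delta_z)^{-1}F$. We integrate Proposition~\ref{prop.two} in time and exchange the two time integrals. Freezing the time in $\mathrm D^2\psi$ and the boundary layers of length $h$ cost $\prec h\theta$, by \eqref{4.stress}. The part $v>h$ of $\Psi$ has gradient $O(|z|\rho_1^{-\lambda})$ and costs $\prec N^{-1}\rho_1^{-\lambda}$. In $\la\nu^{(2)},\mathcal K-F\ra$, the mixed terms $\nu\otimes\bu$ are $\prec\theta\Lambda(1)$. Hence, up to $o(\theta)$ in $L^1(\Omega)$,
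\begin{equation}\label{7.R}
 \mathcal R_t(\phi_*)=\int_0^t\Big\la\mu^{(2)},\mathcal K-F+\frac2NK\cdot\na_z\Psi\Big\ra\dd s-\int_0^t\int\bu(s,\bar x)^2\int(\mathcal K-F)\dd z\,\dd\bar x\,\dd s.
\end{equation}
By \eqref{7.int}, the last term, with its sign, is at most $-ct\theta$. In the first term, the region $|z|\ge\rho_1/2$ contributes $O(N^{-1}\rho_1^{-2\lambda})$, which is negligible. It suffices to show that the kernel in the first term is nonpositive for $|z|\le\rho_1/2$.

{\em Step 2: The sign.} Let $F^0$ be the radial kernel obtained from $F$ by replacing $\mathrm D^2\psi$ with $\mathrm{Id}$. Let $\bar F(|z|)$ be the average of $F^0$ over $B_{|z|}$. The difference $F-F^0$ is $O(t)$ times a sum of bumps. For a bump of scale $\rho$, the gradient of its Newtonian potential is at most $C|z|\rho^{-\lambda}(1+|z|/\rho)^{-d}$. Summing over $\rho$ and using Gauss's theorem for $F^0$, we find that
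\[
 \mathcal K-F+\frac2NK\cdot\na_z\Psi\le\delta_1N\chi_1-S-\frac{2f}{dN}\Big(\zeta\bar F-C_{\delta_2}t\,(|z|+a)^{-\lambda}\Big).
\]
Recall that $f\ge c|z|^{-\lambda}$ for $|z|\ge R_0a$. For small $\delta_1$ and $\delta_2$, we thus have $\zeta F^0\ge0$ everywhere. Also, $\zeta\bar F\ge c|z|^{-\lambda}$ for $|z|\ge2R_0a$, with $c$ independent of $\delta_1$ and $\delta_2$. In this region, $S\ge0$, and the right-hand side is nonpositive if $\delta_1$ and $t$ are small.

Let now $|z|\le2R_0a$, where $\chi_1=0$. If $\kappa>0$, then $S=\delta_2f$ absorbs the error term for small $t$. If $\kappa<0$, then $\bar F\ge dN\chi(z/\delta_2a)$ and $\bar F\ge c_{\delta_2}N$. For small $t$, the term with $\bar F$ is therefore at most $-\frac32f\chi(z/\delta_2a)$, while $-S\le(1+Ct)f\chi(z/\delta_2a)$. So the right-hand side is again nonpositive, and the claim follows from \eqref{7.R}.

\subsection{Regime III}

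Let $\lambda\ge\frac23(d-2)$. We take $t=T$, where $T$ is a small constant if $\lambda<d-2$ and is given by \eqref{2.T} otherwise. Then $\Theta\le C\omega$, and we show that
\begin{equation}\label{7.III}
 \Prob\big(\mathcal R_T(\phi_*)\le-cT\omega\big)\to1.
\end{equation}
By Proposition~\ref{prop.two}, the distances above $r$ contribute $o(T\omega)$. Below $r$, the terms containing $\bu$ are $O(Tr^{d-\lambda})=o(T\omega)$. Since $F^\psi\le-\frac14|z||K|$, it suffices to show that, with probability tending to one,
\begin{equation}\label{7.stress}
 \int_0^T\la\mu^{(2)},|z||K|1_{|z|\le a}\ra\dd s\ge cT\omega.
\end{equation}
We use the clusters of Section~\ref{sec.close}, with $\eps_0$ sufficiently small.

{\em Step 1: Isolated pairs.} Let $\rho=N^{-c_1}\ell$ with a small $c_1>0$, and let $t_n=n\rho^2\le T/2-\rho^2$. We call a pair \emph{eligible} at time $t_n$ if both particles are free, their distance is at most $\rho$, and no third particle is within distance $N^{c_1/2}\rho$ of them. Apply Lemma~\ref{lem.poi} to $N\chi((x-y)/\rho)$ and use Markov's inequality. With probability tending to one, the number of pairs at distance at most $\rho$, averaged over $n$, is at least $cN^2\rho^d=cN^{1-c_1d}$. By (P3) and \eqref{3.nonfree}, the number of those that are not eligible is $\prec N^{1-3c_1d/2}+M^CN\omega$. So the total number of eligible pairs, summed over $n$, is at least $cTN^2\rho^{d-2}$.

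{\em Step 2: Capture.} The distance $R=|X_{ij}|$ satisfies
\begin{equation}\label{7.Rdyn}
 \dd R=\Big(\frac{2(d-1)}R-\frac2N|K(X_{ij})|+e\Big)\dd t+2\,\dd B,
\end{equation}
where $B$ is a Brownian motion and $e$ comes from the other particles. For an eligible pair, Lemma~\ref{lem.core}(ii) keeps the other particles at distance at least $\rho$ during $[t_n,t_{n+1}]$. By (S2), $|e|\le1/\rho$ on this interval. Hence $R$ is bounded above by the solution $\tilde R$ to \eqref{7.Rdyn} with $e=1/\rho$ and $\tilde R(t_n)=\rho$.

Let $r'=\sqrt{\eta a}$, and let $\delta$ be a small constant. If we discard the attraction and rescale by $\rho$, then $\tilde R$ becomes a $d$-dimensional Bessel process with a bounded additional drift. It thus reaches $\delta a$ within time $\rho^2/2$ with probability at least $c(\delta a/\rho)^{d-2}$. On $[r',2\delta a]$, the drift of $\tilde R$ is negative, because $N^{-1}|K|\ge cR^{-1}(a/R)^\lambda$ there. So $\tilde R$ goes on to reach $r'$ within time $a^2$ with probability at least $c$.

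The eligible pairs at time $t_n$ are disjoint, so their Brownian motions are independent given the past. The number of successes minus the sum of their conditional probabilities is a martingale, whose predictable variation is at most that sum. By Step 1, the sum is at least $cTN^2a^{d-2}=cN\omega\to\infty$. Consequently, with probability tending to one, at least $cN\omega$ pairs reach distance $r'$ before time $T/2$. These pairs are disjoint, since they are no longer free afterwards.

{\em Step 3: Binding.} By \eqref{3.nonfree}, only $o(N\omega)$ of these pairs belong to a larger cluster at time $T$. For the others, $|e|\le2/a_2$ at all times, by \eqref{3.outer}. The drift in \eqref{7.Rdyn} is then at most $-N^c/r'$ on $[r',2r']$. To cross this interval upward in a time $v$, the process $2B$ must increase by $r'+N^cv/r'\ge2N^{c/2}\sqrt v$. This does not happen w.o.p., so $R\le2r'$ on $[T/2,T]$. It\^o's formula for $R^2$ gives
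\[
 \frac1N\int_{T/2}^TR\,|K(X_{ij})|\dd s=\frac{dT}2+o(T),
\]
because $r'\le N^{-c}\sqrt T$ and $r'\ll a_2$. Summing over the pairs proves \eqref{7.stress}, hence \eqref{7.III}. This completes the proof of Theorem~\ref{thm.err}.

\subsection{End of the proof of Theorem~\ref{thm.clt}}

Suppose that the stated condition is violated, and exclude for the moment regime III with $\lambda\ge d-2$. By Theorem~\ref{thm.err}(iii), for small fixed $t$ we have $\la\mathcal F_t^N,\phi_*\ra\le\mathcal G_t(\phi_*)-c$ with probability tending to one. By Section~\ref{sec.gauss}, $\mathcal G_t(\phi_*)$ converges in law to $\la\mathcal F_t,\phi_*\ra$. So $\la\mathcal F^N_t,\phi_*\ra$ cannot have the same limit.

In regime III with $\lambda\ge d-2$, we use the time \eqref{2.T}. Then
\[
 \sqrt N\,T\omega=N^{(d-2)/\lambda-1/2-2\eps_*}\to\infty
\]
for small $\eps_*$, provided that $\lambda<2(d-2)$. This is automatic for $d\ge4$, and it is the assumption $\lambda<2$ for $d=3$. Since $\mathcal G_T(\phi_*)$ is bounded in $L^2(\Omega)$, \eqref{7.III} shows that the process $\la\mathcal F^N,\phi_*\ra$ is not tight. \qed

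\appendix
\section{The Riesz kernel without cutoff}

We prove Corollary~\ref{cor}. Let $\mathcal H=|\kappa|N^{-1}\sum_{i<j}\Phi(X_{ij})$, so that the drift is $-\na\mathcal H$, and let $\delta=\min_{i\ne j}|X_{ij}|$. Put $e(z)=z/|z|$, $e(0)=0$, and $v_i=\sum_je(X_{ij})$. The map $e$ is monotone. Hence all terms in
\[
 -v\cdot\na\mathcal H=\frac1{2N}\sum_{i\ne k}\sum_j\big(e(X_{ij})-e(X_{kj})\big)\cdot K(X_{ik})
\]
are nonnegative, and those with $j=k$ sum to at least $cN^{-1}\delta^{-\lambda-1}$. Since $|v|\le N^{3/2}$,
\[
 \Delta\mathcal H-|\na\mathcal H|^2\le CN\delta^{-\lambda-2}-cN^{-5}\delta^{-2\lambda-2}\le N^C.
\]
Moreover, $\E\mathcal H(0)\le CN$. By It\^o's formula and optional stopping, there are no collisions, and $\Prob(\inf_{t\le T}\delta\le\eta)\le N^C\eta^\lambda$.

Choose $V^1$ as in (A2) with $V^1=\Phi$ outside the unit ball, and choose $\beta$ large. With probability tending to one, the systems with and without cutoff then coincide on $[0,T]$. By Lemma~\ref{lem.pde}, $\sqrt N(\bu-u)\to0$ when tested against elements of $\mathcal E$. The corollary now follows from Theorem~\ref{thm.clt}(i), since $(2\lambda-d)/\lambda<1/2$ is equivalent to $\lambda<2d/3$.

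\section{PDE analysis}\label{app.pde}

\begin{lemma}\label{lem.pde}
Let (A1)--(A3) hold, and let $N$ be large.
\begin{enumerate}[\rm(i)]
\item The functions $\bu$ and $\pa_t\bu$ are bounded in $C([0,T];\mathcal S)$, and $\bu\to u$ in this space. If $V^1=\Phi$ outside the unit ball, the rate is $O(\eta^c)$ with $c>0$ independent of $\beta$.
\item For $\phi\in\mathcal E$, the function $\bar T^t_\phi(s)$ and its derivatives in $s$ and $t$ are bounded in $\mathcal E$, and $\bar T^t_\phi(s)\to T^t_\phi(s)$ in $\mathcal E$, uniformly in $s\le t\le T$.
\item All spatial derivatives of $\bar T^t_{\phi_*}(s)-\phi_*$ are $O(t)$, uniformly in $x$, $s$, and $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|f|_{k,q}=\max_{j\le k}\sup_x\la x\ra^q|\mathrm D^jf|$. For $v\le1$, split $\kappa V^\eta=U+U'$ at distance $\sqrt v$. Then $\|U\|_{L^1}\le Cv^{\alpha/2}$ and $\|\na U'\|_{L^1+L^\infty}\le Cv^{(\alpha-1)/2}$. We use
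\[
 g\,\na U*f=\na(g\,U*f)-\na g\,(U*f)
\]
for the term in Leibniz's formula in which all derivatives fall on $f$. For $k\ge1$ and $q\ge d+1$, this gives
\begin{equation}\label{B.bil}
 |P_v\diver(g\,K*f)|_{k,q}\le Cv^{\alpha/2-1}|g|_{k,q}|f|_{k,d+1}.
\end{equation}
For $k\ge2$, at most one of the two factors needs $k$ derivatives. The same estimate holds with $\kappa\na\Phi$ in place of $K$. For the difference $K-\kappa\na\Phi$, it holds with a constant $o(1)$, and with a constant $O(\eta^{d-\lambda-\alpha})$ if $V^1=\Phi$ outside the unit ball.

The singularity in \eqref{B.bil} is integrable. The mild formulation and Gronwall's lemma therefore give local existence, propagation of all weighted norms, and stability with respect to the kernel. This proves (i). If $\lambda<d-1$, then $\|\na\Phi*u\|_\infty\le C\|u\|_{L^1\cap L^\infty}$, so the estimates are linear as long as $u$ stays bounded. This justifies the comment after (A3).

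For (ii), write $b\cdot\na\psi=\diver(b\psi)-\psi\diver b$ and $\bu\na\psi=\na(\bu\psi)-\psi\na\bu$. The same splitting yields
\[
 |P_v(\mathcal L_s-\Delta)\psi|_{k,-q}\le Cv^{\alpha/2-1}|\psi|_{k,-q}\qquad\text{for }k,q\ge0.
\]
Gronwall's lemma gives existence, boundedness, and convergence. The time derivatives are $\pa_s\bar T^t_\phi=-\mathcal L_s\bar T^t_\phi$ and $\pa_t\bar T^t_\phi=\bar T^t_{\mathcal L_t\phi}$.

For (iii), note that $|\mathrm D^jb|\le C_j\la x\ra^{-\lambda-1}$. Hence $\mathcal L_s\phi_*=d+b\cdot x-K*(x\bu)$ is bounded together with all its derivatives. It remains to integrate the formula for $\pa_t\bar T^t_{\phi_*}$ and to use the last estimate with $q=0$.
\end{proof}

\end{document}
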